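\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KL}[2]{\mathbb{D}(#1\,\|\,#2)}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\yes}{\mathsf{Yes}}
\newcommand{\no}{\mathsf{No}}

\title{Semi-Streaming Matching with Exponentially Small Error\\ Requires $\Omega(1/\eps)$ Passes, Even for $\eps = (\log n)^{-1/2+o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
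\maketitle

\begin{abstract}
We prove that a randomized semi-streaming algorithm that $(1-\eps)$-approximates maximum bipartite matching with exponentially high probability needs $\Omega(1/\eps)$ passes. The bound is unconditional, applies to estimating the size of the matching, and holds for every $\eps\ge(\log n)^{-1/2+o(1)}$. The best previous bound was $\Omega(\log(1/\eps))$, which also covers constant error probability; ours does not.

Assadi's $O(\log(n)/\eps)$-pass algorithm has this success guarantee, and he conjectured that far fewer than $1/\eps$ passes might suffice. Our result shows that, with this guarantee, no power of $1/\eps$ can be saved without paying a power of $\log n$. The proof lets all steps of a pointer chase share one vertex set, and hides the pointers by a noise argument based on reverse hypercontractivity.
\end{abstract}

\section{Introduction}

An algorithm in the semi-streaming model~\cite{FKMSZ05} reads the edges of an $n$-vertex graph in an adversarial order, possibly several times, and keeps $n\cdot\mathrm{polylog}(n)$ bits between edges. How many passes does it need to come within a factor $1-\eps$ of the maximum matching? The known algorithms are of two kinds.

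\begin{itemize}
\item \textbf{Passes independent of $n$.} A line of work begun by McGregor~\cite{McG05} has reached $O(1/\eps^2)$ passes, first for bipartite graphs~\cite{ALT21} and recently for general graphs~\cite{Che26}. Both algorithms are deterministic.
\item \textbf{Passes linear in $1/\eps$.} Ahn and Guha~\cite{AG18} achieved $O(\log(n)/\eps)$ passes; see also~\cite{AJJST22}. Assadi~\cite{Ass25} gave a much simpler algorithm with this bound. It succeeds with \emph{exponentially high probability}, that is, with probability $1-\exp(-\Theta(n))$, and it can be derandomized.
\end{itemize}

The lower bounds are exponentially smaller; see Table~\ref{tab}. Assadi and Sundaresan~\cite{AS23} proved that $\Omega(\log(1/\eps))$ passes are needed to estimate the matching size, assuming that certain dense Ruzsa--Szemer\'edi graphs exist. Liu, Naidu, Nguyen and Sundaresan~\cite{LNNS26} proved the same bound unconditionally for algorithms that output the matching. Terao~\cite{Ter26} also credits that bound to Assadi, Konrad, Naidu and Sundaresan. The one-pass case is settled~\cite{AJX26}, and an $\Omega(1/\eps^2)$ bound is known for the particular algorithm of~\cite{ALT21}; see~\cite{KNWW26}.

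Assadi~\cite[Open Question 1]{Ass25} asked whether $O(1/\eps)$ passes suffice for bipartite graphs, and conjectured that the true number may be much smaller. We show that it is not smaller for algorithms as reliable as his.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|l|}
\hline
Reference & Passes & Error probability & Remarks\\
\hline\hline
\cite{ALT21,Che26} & $O(1/\eps^2)$ & $0$ & bipartite; general graphs\\
\cite{Ass25} & $O(\log(n)/\eps)$ & $\exp(-\Theta(n))$ & general weighted graphs\\
\hline\hline
\cite{AS23} & $\Omega(\log(1/\eps))$ & constant & size; conditional\\
\cite{LNNS26} & $\Omega(\log(1/\eps))$ & constant & edges; constant $\eps$\\
This paper & $\Omega(1/\eps)$ & $\exp(-n/\mathrm{polylog}(n))$ & size; $\eps\ge(\log n)^{-1/2+o(1)}$\\
\hline
\end{tabular}
\caption{Upper bounds (top) and lower bounds (bottom) for semi-streaming $(1-\eps)$-approximate matching. ``Size'' and ``edges'' say what the algorithm must output.}
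\label{tab}
\end{table}

\subsection*{Our Contributions}

In outline, the lower bound works as follows.

\begin{center}
\fbox{\parbox{0.92\textwidth}{
\begin{enumerate}
\item Make the matching size depend on a chain of $\Theta(1/\eps)$ pointers. Each step of the chain uses a hidden $\Theta(\eps)$ fraction of one common vertex set.
\item Put edges in the stream for \emph{every} value of every pointer. Then \emph{jam} the wrong values along the chain, so that their edges have a tiny vertex cover.
\item Show that, with probability $\exp(-o(n))$, the algorithm notices the jamming of only one step per pass.
\end{enumerate}}}
\end{center}

\paragraph{Prior approaches.}
The multi-pass bounds of~\cite{AS23,LNNS26} are recursive. Each further pass is defeated by another level of Ruzsa--Szemer\'edi graphs, and each level shrinks the relative gap in the matching size by a constant factor. So $p$ passes are ruled out only for $\eps=2^{-\Theta(p)}$.

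\paragraph{Our approach.}
We use no recursion. A step of our chain moves $\Theta(\eps n)$ disjoint augmenting paths from one \emph{cell} of the vertex set to another. Every vertex lies in many cells, and the edges between two cells almost preserve membership in all the others. The union of the cells on the chain is therefore almost closed, and the gap does not decay along the chain.

The pointers have short descriptions, so they cannot simply be written in the stream. Instead, each possible step is offered many times, each time to a small random set of vertices. For an open step these sets are independent and cover almost everything. For a jammed step they are noisy copies of a single set. The noise matters: exact copies could be recognized by fingerprinting with exponentially small error.

Several ingredients have precedents. Cells defined by nearly orthogonal vectors come from Fischer et al.~\cite{FLNRRS02}, and were brought to streaming matching in~\cite{GKK12,Kap13}. Presenting a chain in reverse order is standard in pointer-chasing bounds such as~\cite{GO13}. Chakrabarti and Kale~\cite{CK16} used the hardness of telling equal sets from different ones to prove deterministic lower bounds for estimation problems. Reverse hypercontractivity~\cite{MOS13} was used for converse theorems in information theory in~\cite{LvHV20}.

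We call a number in $[(1-\eps)\mu(G),\mu(G)]$ a \emph{$(1-\eps)$-estimate} of the maximum matching size $\mu(G)$. An algorithm that finds a $(1-\eps)$-approximate matching also yields such an estimate.

\begin{result}\label{res:main}
Fix a constant $a\ge1$. Suppose an algorithm uses at most $n\log^a n$ bits and, on every $n$-vertex bipartite graph, outputs a $(1-\eps)$-estimate with probability at least $1-\exp(-n/\log^a n)$. Then its number of passes is
\[
\Omega\left(\min\left\{\frac1\eps,\ \frac{\sqrt{\log n}}{(\log\log n)^{5/2}}\right\}\right).
\]
\end{result}

Result~\ref{res:main} covers deterministic algorithms and the randomized algorithms of~\cite{Ass25}. It follows from a trade-off between passes, space and error.

\begin{result}\label{res:tradeoff}
There is a constant $c>0$ such that the following holds for all large $n$. Let $p\ge1$ and $R\ge\log n$ satisfy
\begin{equation}\label{eq:range}
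p^2\cdot\log R\cdot(\log\log n)^4\le c\log n,
\end{equation}
and let $\eps\le1/(2400p)$. Then every $p$-pass algorithm with at most $Rn$ bits fails to output a $(1-\eps)$-estimate, on some simple $n$-vertex bipartite graph, with probability at least $2^{-n/R}$.
\end{result}

These results fall short of a full answer to Assadi's question in two ways. They do not apply to algorithms with constant or inverse-polynomial error probability. They also leave open whether $O(1/\eps)$ passes can be achieved.

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are in base $2$ unless written $\ln$. The order of the stream is the same in every pass. An algorithm may be non-uniform and has free access to a random string; only the state it keeps between edges counts as space.

\subsection{Matchings and Disjoint Paths}

A \emph{network} is a loopless directed graph whose vertices are \emph{sources} (with no incoming arcs), \emph{sinks} (with no outgoing arcs) and \emph{relays}. A \emph{cut} is a set of vertices that meets every source--sink path.

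The bipartite graph of a network is defined as follows. Every source is a left vertex and every sink is a right vertex. Every relay has a left copy and a right copy, joined by an edge. Every arc gives an edge from its tail on the left to its head on the right.

\begin{fact}\label{fact:menger}
If the network has $m$ relays, the maximum matching of its bipartite graph has size $m$ plus the minimum size of a cut.
\end{fact}

Indeed, the augmenting paths of the matching formed by the $m$ relay edges are exactly the source--sink paths, and Menger's theorem applies.

\subsection{Divergence and Noise}

We write $\KL{\mathsf P}{\mathsf P'}$ for Kullback--Leibler divergence in bits. The following facts are standard~\cite{CT06}.

\begin{fact}\label{fact:kl}
\begin{enumerate}
\item[(i)] If $\mathsf P'=\prod_j\mathsf P'_j$ and $\mathsf P$ has marginals $\mathsf P_j$, then $\sum_j\KL{\mathsf P_j}{\mathsf P'_j}\le\KL{\mathsf P}{\mathsf P'}$.
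\item[(ii)] If $\KL{\mathsf P}{\mathsf P'}\le\kappa$ and an event $A$ has $\mathsf P(A)\ge1/2$, then $\mathsf P'(A)\ge2^{-2\kappa-2}$.
\end{enumerate}
\end{fact}

Let $Z$ be a vector of independent $\mathrm{Bernoulli}(\gamma)$ bits. A \emph{$\xi$-noisy copy} of $Z$ keeps each bit with probability $1-\xi$ and otherwise redraws it from $\mathrm{Bernoulli}(\gamma)$, independently. Let $\mathcal T_\xi f(Z)$ be the expectation of $f$ at a $\xi$-noisy copy of $Z$.

\begin{fact}[Reverse hypercontractivity~\cite{MOS13}]\label{fact:rhc}
For $\gamma,\xi\in(0,1)$ and every nonnegative function $f$ that is not identically zero,
\[
\E\big[\log\mathcal T_\xi f(Z)\big]\ \ge\ \frac1\xi\log\E\big[f(Z)^\xi\big].
\]
\end{fact}

This is the inequality $\|T_tf\|_q\ge\|f\|_r$ for $q<r<1$ and $t\ge\ln\frac{1-q}{1-r}$, which~\cite{MOS13} proves for products of resampling operators. We take $q=0$, $r=\xi$ and $e^{-t}=1-\xi$.

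\section{The Hard Graphs}\label{sec:graphs}

In this section we define the graphs and bound their matching sizes. No algorithm is involved yet.

\paragraph{Parameters.}
Fix $n,p,R$ as in Result~\ref{res:tradeoff}, and put $T=p+1$. Let $Q=2^k$ be the power of two with $300T\le Q<600T$. For a large absolute constant $C_0$, set
\begin{gather*}
D=\lceil C_0T^8R^2\rceil,\qquad \beta=\frac1{1800Tk},\qquad d=\lceil4\beta^{-2}\ln(6TD^5)\rceil,\\
\eta=\frac1{200Q},\qquad \gamma=\frac{\eta}{6DT},\qquad P=\left\lceil\frac{\ln(3T/\eta)}{\gamma}\right\rceil,\qquad \xi=\frac1P.
\end{gather*}
Let $X=(\Z_{2d}^d)^k$. Let $N$ be the largest multiple of $100$ with $2(Q+1)N|X|\le n$, and put $F=N|X|$ and $\theta=N/100$.

We check that $N$ is large. By~\eqref{eq:range} we have $T\le\log n\le R$, so $\log D=O(\log R)$ and $d\le\mathrm{polylog}(n)$. Hence
\[
\log|X|=kd\log(2d)=O\big(p^2\log R\,(\log\log n)^4\big).
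\]
If $c$ is small enough, then $|X|\le\sqrt n$ and so $N\ge n^{1/3}$. Also $T,Q,P\le R^{O(1)}=n^{o(1)}$. The maximality of $N$ gives
\begin{equation}\label{eq:F}
F\ge\frac n{8Q}\ge\frac n{4800T}.
\end{equation}

\paragraph{Nodes and links.}
The pointers move in an auxiliary directed graph. Its \emph{nodes} are the triples $(t,j,w)$, where $t\in[T]$, $j\in[D]^3$, and $w$ is a string over $[D]$ of length $0$, $1$ or $2$. There is also a terminal $\top$. For each node $(t,j,w)$ and each $b\in[D]$ there is a \emph{link} from $(t,j,w)$ to
\[
\begin{cases}
(t,j,wb)&\text{if }|w|<2,\\
(t+1,wb,\emptyset)&\text{if }|w|=2\text{ and }t<T,\\
\top&\text{if }|w|=2\text{ and }t=T.
\end{cases}
\]
This link has \emph{phase} $t$ and \emph{label} $(j,|w|+1,b)$. Let $\Lambda=[D]^3\times[3]\times[D]$ be the set of labels.

Put $j_1=j_{T+1}=(1,1,1)$, and call $\rho=(1,j_1,\emptyset)$ the root. Any choice of pointers $j_2,\dots,j_T\in[D]^3$ defines a path from $\rho$ to $\top$, which we call the \emph{chain}. In phase $t$, the chain takes the three links labeled $(j_t,i,j_{t+1}(i))$ for $i=1,2,3$. It has $3T$ nodes besides $\top$.

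Each pointer is spelled out in three letters so that it has $D^3$ values while only $O(D)$ labels per phase need to be jammed. This lets us use the same $D$ in every phase.

\paragraph{Cells.}
There are at most $3TD^5$ nodes. By Hoeffding's inequality and a union bound, we can give each node $\nu$ a vector $a_\nu\in\{-1,1\}^d$ such that
\[
|\langle a_\nu,a_{\nu'}\rangle|\le\beta d\qquad\text{for all }\nu\ne\nu'.
\]
For $x=(x_1,\dots,x_k)\in X$, define
\[
\varphi_\nu(x)=\big(\langle a_\nu,x_1\rangle,\dots,\langle a_\nu,x_k\rangle\big)\in\Z_{2d}^k.
\]
If $x$ is uniform, so is $\varphi_\nu(x)$. The \emph{cell} of $\nu$ is
\[
C_\nu=\big\{x:\varphi_\nu(x)\in\{0,\dots,d-1\}^k\big\}.
\]
It has size $|X|/Q$.

For $\lambda\in\{0,1\}^k$, adding $(\lambda_1a_\nu,\dots,\lambda_ka_\nu)$ to $x$ adds $d\lambda$ to $\varphi_\nu(x)$. Exactly one choice of $\lambda$ moves $x$ into $C_\nu$; call the resulting point $\pi_\nu(x)$. Every point of $C_\nu$ has exactly $Q$ preimages under $\pi_\nu$. Near-orthogonality gives, with distances measured around the circle $\Z_{2d}$,
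\begin{equation}\label{eq:move}
\varphi_\omega(\pi_\nu(x))\text{ is within }\beta d\text{ of }\varphi_\omega(x)\text{ in every coordinate, for all nodes }\omega\ne\nu.
\end{equation}
We also put $\pi_\top(x)=x$.

The \emph{core} $C_\nu^-$ consists of the points for which all coordinates of $\varphi_\nu$ lie in $[2\beta d,\ d-1-2\beta d]$. The \emph{halo} $C_\nu^+$ consists of the points for which all coordinates are within $\beta d$ of $\{0,\dots,d-1\}$. Since $\beta d\ge1$, the core excludes at most $6\beta d$ of the $d$ values in each coordinate. Therefore
\begin{equation}\label{eq:core}
|C_\nu\setminus C_\nu^-|\le6\beta k\,\frac{|X|}Q,
\qquad
|C_\nu^+|\le(1+2\beta)^k\frac{|X|}Q\le\frac{2|X|}Q.
\end{equation}

\paragraph{Slots.}
The stream will have $T$ \emph{blocks} of $P$ \emph{slots} each. The following coloring makes the slots edge-disjoint, so that the graph is simple.

\begin{lemma}\label{lem:color}
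There is a map $\chi$ from $[QN]\times[QN]$ to the set of slots with the following property. For all $I,I'\subseteq[QN]$ of size $\theta$, and every map $g$ from $I$ to slots, some pair $(i,i')\in I\times I'$ has $\chi(i,i')=g(i)$.
\end{lemma}
\begin{proof}
Let $K=TP$ and choose $\chi$ uniformly at random. A given triple $(I,I',g)$ violates the property with probability at most $e^{-\theta^2/K}$. There are at most $4^{QN}K^\theta$ triples. Since $N\ge n^{1/3}$ and $K,Q\le n^{o(1)}$, the product of these two numbers is less than $1$.
\end{proof}

\begin{construction}\label{con}
For each $x\in X$, the network has three \emph{fibers over $x$}: one of $N$ sources, one of $N$ sinks, and one of $QN$ relays. Vertices in a fiber are numbered from $1$. Let $\Omega=X\times[QN]$ be the set of relays, so $|\Omega|=QF$. Every source over $x$ has an arc to every relay over $\pi_\rho(x)$.

Each slot is given a \emph{configuration} $W\in\{0,1\}^{\Lambda\times\Omega}$. Consider a slot in block $t$. For every link $\nu\to\nu'$ of phase $t$, with label $\ell$, and every $x\in X$, the slot contains the arc
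\[
(\pi_\nu(x),i)\longrightarrow(\pi_{\nu'}(x),i')
\]
whenever $W(\ell,(\pi_\nu(x),i))=1$ and $\chi(i,i')$ is this slot. The tail is a relay. The head is a sink if $\nu'=\top$, and a relay otherwise. Loops are omitted, and each arc is listed once.

Let $G$ be the bipartite graph of this network, padded with isolated vertices to $n$ vertices. The stream first lists the relay edges and source edges, which do not depend on the configurations. It then lists blocks $T,T-1,\dots,1$, in this order, slot by slot.
\end{construction}

For $t\le p$, the \emph{jammed labels of block $t$} are the labels $(j_t,i,b)$ with $b\ne j_{t+1}(i)$. The jammed labels of block $T$ are all labels $(j_T,i,b)$. We consider two conditions on the configurations.

\begin{itemize}
\item[(Y)] All but $F/100$ relays $r$ have the following property. For every link of the chain, with phase $t$ and label $\ell$, some slot of block $t$ has $W(\ell,r)=1$.
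\item[(N)] All but $F/100$ relays $r$ have the following property. For every block, every slot in it and every jammed label $\ell$ of that block, $W(\ell,r)=0$.
\end{itemize}

\begin{theorem}\label{thm:gap}
If \textup{(Y)} holds, then $\mu(G)\ge(Q+0.9)F$. If \textup{(N)} holds, then $\mu(G)\le(Q+0.1)F$.
\end{theorem}

By Fact~\ref{fact:menger}, the theorem follows from the next two lemmas.

\begin{lemma}
If \textup{(Y)} holds, every cut has size at least $0.9F$.
\end{lemma}
\begin{proof}
Call $x\in X$ \emph{good} if it lies in no halo of a node of the chain. By~\eqref{eq:core}, at least a $1-6T/Q\ge0.98$ fraction of the points are good. The \emph{route} of $x$ is the following sequence of fibers: the sources over $x$, the relays over $\pi_\nu(x)$ for the successive nodes $\nu$ of the chain, and the sinks over $x$.

If $x$ is good, then by~\eqref{eq:move} the point $\pi_\nu(x)$ lies in $C_\nu$ and in no other cell of the chain. So the fibers on a good route are distinct, and each relay fiber lies on at most $Q$ good routes. Each source or sink fiber lies on one route.

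Take any cut, and let $B$ be its union with the exceptional relays in (Y). We claim that every good route has a fiber with fewer than $2\theta$ vertices outside $B$.

Suppose not. We show by induction that, in each fiber of the route after the first, at least $\theta$ vertices can be reached from a source by a path avoiding $B$. This is clear for the first relay fiber. Let $I$ index $\theta$ such relays in the current fiber, and let $\ell$ be the label of the next link. For each $i\in I$, condition (Y) gives a slot $g(i)$ of the appropriate block in which the bit of $\ell$ at relay $i$ equals $1$. By Lemma~\ref{lem:color}, fewer than $\theta$ vertices of the next fiber receive no arc from $I$. So at least $\theta$ of its vertices outside $B$ do receive one. The induction ends with a source--sink path avoiding the cut, a contradiction.

Charge each good route to a fiber given by the claim. A charged source or sink fiber contains at least $N-2\theta$ vertices of $B$. A charged relay fiber contains at least $QN-2\theta\ge Q(N-2\theta)$ of them, and is charged at most $Q$ times. Thus
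\[
|B|\ge0.98|X|(N-2\theta)\ge0.96F.
\]
At most $F/100$ of these vertices are outside the cut.
\end{proof}

\begin{lemma}
If \textup{(N)} holds, there is a cut of size at most $0.1F$.
\end{lemma}
\begin{proof}
Call the nodes of the chain from $\rho$ up to and including $(T,j_T,\emptyset)$ \emph{true}. Let $U$ be the union of their cells. Let $B$ consist of:
\begin{itemize}
\item the relays over $C_\omega\setminus C_\omega^-$ for true $\omega$, at most $3T\cdot6\beta k\cdot F=F/100$ of them by~\eqref{eq:core};
\item the sinks over $U$, at most $3TF/Q\le F/100$ of them;
\item the at most $F/100$ exceptional relays in (N).
\end{itemize}
We show that a path that starts at a source and avoids $B$ stays over $U$ after its first arc. Such a path cannot reach a sink, so $B$ is a cut.

The first arc enters a relay over $C_\rho\subseteq U$. Now consider an arc that leaves a relay outside $B$ over a point $y\in U$. Then $y\in C_\omega^-$ for some true $\omega$. The arc comes from a link $\nu\to\nu'$ and a point $x$ with $y=\pi_\nu(x)$, and its head lies over $y'=\pi_{\nu'}(x)$.

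Suppose $\nu$ is true. The relay is not exceptional, so the label of the link is not jammed. Every link that leaves a true node either has a jammed label or enters the next true node. Hence $\nu'$ is true and $y'\in C_{\nu'}\subseteq U$.

Suppose $\nu$ is not true, so $\omega\ne\nu$. If $\omega=\nu'$, then $y'\in C_\omega$ by definition. Otherwise~\eqref{eq:move} shows that $\varphi_\omega(y')$ is within $2\beta d$ of $\varphi_\omega(y)$ in every coordinate. Since $y$ is in the core, again $y'\in C_\omega\subseteq U$.
\end{proof}

\section{The Streaming Lower Bound}\label{sec:stream}

We now choose the configurations at random and prove Result~\ref{res:tradeoff}.

Let $\sB$ be the \emph{base} distribution on configurations, in which all bits are independent $\mathrm{Bernoulli}(\gamma)$. The \emph{hidden variables} $h$ consist of uniform pointers $j_2,\dots,j_T\in[D]^3$ and configurations $Z_1,\dots,Z_T\sim\sB$, all independent.

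Given $h$, let $\sJ_t$ be the following distribution on configurations. The bits of the jammed labels of block $t$ form a $\xi$-noisy copy of the same bits of $Z_t$. All other bits are independent $\mathrm{Bernoulli}(\gamma)$. Note that $\sJ_t$ has full support and depends only on $(j_t,j_{t+1},Z_t)$.

In both input distributions we first draw $h$ and then draw the slots independently.
\begin{itemize}
\item $\no$: every slot of block $t$ is drawn from $\sJ_t$, for all $t\le T$.
\item $\yes$: the same, except that the slots of block $T$ are drawn from $\sB$.
\end{itemize}

\begin{lemma}\label{lem:promise}
Condition \textup{(Y)} fails under $\yes$, and condition \textup{(N)} fails under $\no$, each with probability at most $e^{-F/600}$.
\end{lemma}
\begin{proof}
Fix the pointers. The bits of different relays are then independent.

Under $\yes$, the bits of the labels on the chain are independent $\mathrm{Bernoulli}(\gamma)$. So a relay is exceptional for (Y) with probability at most $3T(1-\gamma)^P\le\eta$.

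Under $\no$, a given jammed bit equals $1$ in some slot of its block with probability at most $\gamma+P\xi\gamma=2\gamma$. Each block has at most $3D$ jammed labels. So a relay is exceptional for (N) with probability at most $6DT\gamma=\eta$.

In both cases the expected number of exceptional relays is at most $\eta QF=F/200$. The Chernoff bound finishes the proof.
\end{proof}

The next lemma says that jamming the labels of a random pointer value does not make any fixed event much less likely.

\begin{lemma}\label{lem:jam}
Fix $2\le t\le T$ and a nonempty set $\CC$ of configurations. Then, over the choice of $h$,
\[
\E\left[\log\frac{\sB(\CC)}{\sJ_t(\CC)}\right]\le\frac1{\xi D^3}\log\frac1{\sB(\CC)}.
\]
\end{lemma}
\begin{proof}
Fix $j_{t+1}$. For $j\in[D]^3$, let $A_j$ be the set of bits that are jammed in block $t$ when $j_t=j$. These sets are disjoint.

Consider $\sB$ conditioned on $\CC$. Let $f_j$ be the density of its marginal on $A_j$ with respect to the corresponding marginal of $\sB$. Put $I_j=\E_\sB[f_j\log f_j]$. By Fact~\ref{fact:kl}(i),
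\[
\sum_jI_j\le\log\frac1{\sB(\CC)}.
\]
When $j_t=j$, the distribution $\sJ_t$ differs from $\sB$ only on $A_j$, and so
\[
\sJ_t(\CC)=\sB(\CC)\cdot\mathcal T_\xi f_j(Z_t).
\]
Jensen's inequality for the probability measure $f_j\sB$ gives
\[
\E_\sB[f_j^\xi]=\E_{f_j\sB}[f_j^{\xi-1}]\ge2^{-(1-\xi)I_j}\ge2^{-I_j}.
\]
Fact~\ref{fact:rhc} therefore gives $\E[\log\mathcal T_\xi f_j(Z_t)]\ge-I_j/\xi$. It remains to average over the $D^3$ values of $j$.
\end{proof}

Fix a deterministic $p$-pass algorithm with $S\le Rn$ bits. Its \emph{transcript} $\Pi$ lists its state at the end of every slot in every pass. The transcript determines the output, and also the state at the start of every slot. We now use $\yes$ and $\no$ also for the resulting distributions of $(h,\Pi)$.

\begin{lemma}\label{lem:hybrid}
There is a distribution $\sH$ on pairs $(h,\Pi)$ such that $\KL\sH\yes$ and $\KL\sH\no$ are both at most
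\[
\kappa:=\frac{T^2P^2S}{D^3}.
\]
\end{lemma}
\begin{proof}
Consider slot $u$ of block $t$. Let $\CC^s_{t,u}$ be the set of configurations of this slot that take its recorded start state to its recorded end state in each of the passes $1,\dots,s$. In particular, $\CC^0_{t,u}$ contains all configurations.

An input produces $\Pi$ exactly when each slot's configuration lies in its set $\CC^p_{t,u}$. Hence
\begin{equation}\label{eq:rect}
\no(\Pi\mid h)=\prod_{t,u}\sJ_t(\CC^p_{t,u}).
\end{equation}
The same formula holds for $\yes$, with $\sB$ in place of $\sJ_T$.

To sample from $\sH$, draw $h$ as before and generate the transcript in order. On reaching slot $u$ of block $t$ in pass $s$, draw a configuration
\[
\text{from $\sB$ if $s<t$,}\qquad\text{from $\sJ_t$ if $s\ge t$,}
\]
conditioned in either case on lying in $\CC^{s-1}_{t,u}$. Run the algorithm on this slot and record the end state. The conditioning is well defined, because the set is nonempty and both distributions have full support.

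The probabilities of the recorded states telescope:
\[
\sH(\Pi\mid h)=\prod_{t,u}\sB(\CC^{t-1}_{t,u})\cdot\frac{\sJ_t(\CC^p_{t,u})}{\sJ_t(\CC^{t-1}_{t,u})}.
\]
For $t=T$ the fraction equals $1$. Comparing with~\eqref{eq:rect},
\begin{equation}\label{eq:sum}
\KL\sH\no=\sum_{t=1}^T\sum_{u=1}^P\E_\sH\left[\log\frac{\sB(\CC^{t-1}_{t,u})}{\sJ_t(\CC^{t-1}_{t,u})}\right].
\end{equation}
The divergence $\KL\sH\yes$ is the same sum without the terms for $t=T$. We show that every term is at most $pS/(\xi D^3)$.

The terms for $t=1$ are zero. Let $t\ge2$. The set $\CC^{t-1}_{t,u}$ is determined once block $t$ has been read in pass $t-1$. Blocks are read in decreasing order, so at that moment block $t-1$ has not yet been read in that pass. Thus the process has used $\sJ_{t'}$ only for $t'\le t-2$. These distributions involve only $j_1,\dots,j_{t-1}$ and $Z_1,\dots,Z_{t-2}$. Hence, under $\sH$, the set $\CC^{t-1}_{t,u}$ is independent of $(j_t,j_{t+1},Z_t)$.

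By Lemma~\ref{lem:jam}, the term in~\eqref{eq:sum} is therefore at most
\[
\frac1{\xi D^3}\,\E_\sH\left[\log\frac1{\sB(\CC^{t-1}_{t,u})}\right]
=\frac1{\xi D^3}\sum_{s=1}^{t-1}\E_\sH\left[\log\frac{\sB(\CC^{s-1}_{t,u})}{\sB(\CC^s_{t,u})}\right].
\]
For $s<t$, the ratio $\sB(\CC^s_{t,u})/\sB(\CC^{s-1}_{t,u})$ is the probability of the recorded end state given the past. Each expectation on the right is thus the conditional entropy of an $S$-bit state, which is at most $S$. This proves the bound on each term. There are $TP$ terms, $p\le T$ and $\xi=1/P$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Result~\ref{res:tradeoff}]
We have $P=O(DT^2\log T)$, and so
\[
\kappa=O\left(\frac{T^6\log^2T\cdot Rn}{D}\right)=O\left(\frac n{C_0TR}\right).
\]
Using~\eqref{eq:F}, we can fix $C_0$ so that, for all large $n$,
\begin{equation}\label{eq:kappa}
2\kappa+4\le n/R\qquad\text{and}\qquad e^{-F/600}\le2^{-2\kappa-3}.
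\end{equation}

Call an output \emph{large} if it exceeds $(Q+0.1)F$. Since $T\le2p$, we have $\eps\le1/(1200T)<1/(2Q)$. Hence $(1-\eps)(Q+0.9)>Q+0.1$. By Theorem~\ref{thm:gap}, a correct output is large when (Y) holds and is not large when (N) holds.

Fix the algorithm's random string and apply Lemma~\ref{lem:hybrid}. Under $\sH$, one of the events ``large'' and ``not large'' has probability at least $1/2$. By Fact~\ref{fact:kl}(ii), that event has probability at least $2^{-2\kappa-2}$ under both $\yes$ and $\no$. By Lemma~\ref{lem:promise} and~\eqref{eq:kappa}, the algorithm errs with probability at least $2^{-2\kappa-3}$ on one of the two input distributions.

On their equal mixture, it therefore errs with probability at least $2^{-2\kappa-4}\ge2^{-n/R}$. This holds for every random string, and the mixture does not depend on the string. By averaging, the randomized algorithm errs with probability at least $2^{-n/R}$ on some fixed input.
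\end{proof}

\begin{proof}[Proof of Result~\ref{res:main}]
Take $R=\log^{a+1}n$, so that $2^{-n/R}>\exp(-n/\log^an)$ for large $n$. By Result~\ref{res:tradeoff}, the number of passes $p$ either exceeds $1/(2400\eps)$ or violates~\eqref{eq:range}. In the second case, $p^2(a+1)(\log\log n)^5>c\log n$.
\end{proof}

\section{Further Extensions and Discussions}

\subsection{Trading $1/\eps$ for $\log n$}

Because Result~\ref{res:main} holds for subconstant $\eps$, it also constrains algorithms whose number of passes depends on $n$.

\begin{corollary}
Suppose a $(1-\eps)$-approximation algorithm for bipartite matching uses $n\cdot\mathrm{poly}(\log n,1/\eps)$ bits and $O(\eps^{-x}\log^yn)$ passes, for constants $x,y\ge0$. If it succeeds with exponentially high probability, then $x+2y\ge1$.
\end{corollary}
\begin{proof}
Set $\eps=(\log n)^{-1/2}$. The algorithm makes $O((\log n)^{x/2+y})$ passes, while Result~\ref{res:main} requires $(\log n)^{1/2-o(1)}$.
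\end{proof}

For example, such an algorithm whose passes grow like $\eps^{-1/2}$ must pay a factor of at least $(\log n)^{1/4-o(1)}$.

\subsection{More Space and Larger Error}

For constant $\eps$ and $p\le1/(2400\eps)$, condition~\eqref{eq:range} allows $R=n^{\Omega(\eps^2/(\log\log n)^4)}$. So the lower bound holds for space $nR$ and error probability below $2^{-n/R}$ with this $R$. In particular, no factor in the space that depends only on $\eps$ can circumvent it.

\subsection{Related Problems}

Result~\ref{res:main} applies a fortiori to general and weighted graphs. By K\H{o}nig's theorem, it applies to estimating the size of a minimum vertex cover in bipartite graphs.

Our networks have either at least $0.9F$ or at most $0.1F$ vertex-disjoint source--sink paths. So approximating the maximum number of such paths within a factor less than $9$ takes $(\log n)^{1/2-o(1)}$ passes, under the space and error bounds of Result~\ref{res:main}.

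\section{Concluding Remarks and Open Questions}

We have shown that, with exponentially small error, the $O(1/\eps)$ passes sought in~\cite{Ass25} would be optimal for all $\eps\ge(\log n)^{-1/2+o(1)}$.

The restriction on the error is not an artifact of our estimates. Our pointers take only $n^{o(1)}$ values, and we expect that sampling a few relays for each link reveals the jammed labels with high probability. A bound for constant error would need pointers that sampling cannot read.

\begin{quote}
\textbf{Open question 1:} \emph{For constant $\eps$, are $\Omega(1/\eps)$ passes also needed when the error probability is $1/3$?}
\end{quote}

The limit of roughly $\sqrt{\log n}$ passes comes from the geometry. A chain of $T$ cells needs inner products of about $1/T$, and hence dimension about $T^2$.

\begin{quote}
\textbf{Open question 2:} \emph{Does the $\Omega(1/\eps)$ bound extend down to $\eps=(\log n)^{-1+o(1)}$?}
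\end{quote}

\end{document}
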